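\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\KK}{\mathbb K}\newcommand{\EE}{\mathbb E}\newcommand{\bS}{\mathbb S}\newcommand{\dS}{\dot{\mathbb S}}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}
\newcommand{\sG}{\mathsf G}\newcommand{\sT}{\mathsf T}\newcommand{\sK}{\mathsf K}
\newcommand{\se}{\mathsf e}\newcommand{\sff}{\mathsf f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fw}{\mathfrak w}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
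\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\PGSp}{\mathrm{PGSp}}\newcommand{\PGSO}{\mathrm{PGSO}}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Res}{Res}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Central $L$-values and Periods on Spherical Varieties of $E_7$ and $\PGSO_{12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare two relative trace formulas for the strongly tempered models of $\PGL_6$, $\PGSO_{12}$ and $E_7$, and prove the fundamental lemma for the whole spherical Hecke algebra at every finite place. This expresses the periods through the central value of the $L$-function of degree $20$, $32$ or $56$. For generic cusp forms of level one over a totally real field, tempered at one finite place, we deduce that a non-zero central value forces a non-zero period on a quaternionic inner form, as conjectured by Ginzburg--Rallis and Wan--Zhang.
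\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Periods and central values}
Cai and Fan \cite{CF} study the canonical local periods of strongly tempered spherical varieties in families. Their aim is to divide a global period by these local periods and so obtain a $p$-adic $L$-function. This presupposes that the global period computes a central $L$-value, as conjectured by Sakellaridis--Venkatesh \cite{SV}. That conjecture is known for triple products \cite{HK,Ic2} and for the unitary Gan--Gross--Prasad pairs \cite{BLZZ,BCZ}. Wan--Zhang \cite{WZ} list ten further strongly tempered models, Whittaker inductions included, and compute their unramified local periods. We treat three of them, including the only one on an exceptional group.

Let $k$ be a number field and let $G$ be $\PGL_6$, $\PGSO_{12}$ or the split adjoint group $E_7$. Let $\rho$ be the exterior cube, half-spin or $56$-dimensional representation of the dual group. For each quaternion algebra $D$ over $k$ there is an inner form $G_D$ with a parabolic subgroup $M_DU$ of Levi type $A_1^3$, and a generic character $\psi_U$ of $U$ with stabilizer $H_D=D^\times/\Gm$. The period of a cusp form on $G_D(\A)$ is
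\[\cP(\varphi)=\int_{[H_D]}\int_{[U]}\varphi(uh)\ov{\psi_U(u)}\,du\,dh.\]

\begin{conj}[\cite{GR,WZ}]\label{conj}
For a globally generic cuspidal representation $\pi$ of $G(\A)$, the following are equivalent:
\begin{enumerate}
\item $L(\frac12,\pi,\rho)\neq0$;
\item for some $D$, the period $\cP$ is non-zero on a cuspidal representation of $G_D(\A)$ nearly equivalent to $\pi$.
\end{enumerate}
\end{conj}
We have written near equivalence classes in place of the conjectural tempered packets of \cite{WZ}. For $\PGL_6$ and split $D$, the implication $(2)\Rightarrow(1)$ is studied by the residue method in \cite{PWZ}. The implication $(1)\Rightarrow(2)$ asks for more, since one has to produce automorphic forms on $G_D$. We know of no earlier case of it for $E_7$.

\subsection{Main results}
Write $L^S$ for the Euler product outside a set $S$ of places.

\begin{thm}[\S\ref{sec-nv}]\label{main}
Let $k$ be totally real. Let $\pi$ be a globally generic cuspidal representation of $G(\A)$ which is unramified at all finite places and tempered at one of them. If $L^\infty(s,\pi,\rho)$ does not vanish at $s=\frac12$, then there exist
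\begin{itemize}
\item a quaternion algebra $D$, split at all finite places, and
\item a cuspidal representation $\pi_D$ of $G_D(\A)$ with $\pi_{D,v}\cong\pi_v$ for all finite $v$,
\end{itemize}
such that $\cP$ is non-zero on $\pi_D$.
\end{thm}

This comes from an identity which holds at any level and over any number field. Let $Z(\varphi,\Psi)$ be the value at the centre of the Rankin--Selberg integral of Ginzburg--Rallis and Ginzburg, recalled in \S\ref{sec-inputs}. It pairs a Fourier coefficient of $\varphi$ with a Siegel Eisenstein series on $\PGSp_6$, and it represents $L^S(\frac12,\pi,\rho)$. Let $\cW$ be the Whittaker coefficient and let $\cP^-$ be the period formed with the opposite group $U^-$.

\begin{thm}[\S\ref{sec-id}]\label{identity}
Let $\pi$ be a cuspidal representation of $G(\A)$. Let $S$ be a finite set containing the infinite places and those where $\pi$ or $D$ ramifies, and assume that $\pi$ is tempered at some $v_0\notin S$. Let $\Pi$ (resp.\ $\Pi_D$) be the Hilbert sum of the cuspidal representations of $G(\A)$ (resp.\ $G_D(\A)$) which agree with $\pi$ outside $S$. Let $f'$ and $(f,\phi)$ be matching test data which are basic outside $S$ and supported in the open cells at $S$. Then
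\[\sum_{\varphi\in\Pi_D}\cP^-(R(f')\varphi)\,\ov{\cP(\varphi)}=c\sum_{\varphi\in\Pi}\cW(R(f)\varphi)\,\ov{Z(\varphi,\ov{\Psi_\phi})}.\]
Here the sums run over orthonormal bases, and $c>0$ depends only on the Haar measures.
\end{thm}

Matching is defined in \S\ref{sec-orb} by two families of orbital integrals $O$ and $\wt O$, both indexed by $M_D$. The local input is the following.

\begin{thm}[Fundamental lemma, \S\ref{sec-FL}]\label{FL}
Let $F$ be any finite extension of $\mathbb Q_p$, with ring of integers $\cO$. Let $D=M_2(F)$, let $\psi$ have conductor $\cO$, and let $\phi_0$ be the characteristic function of $M_2(\cO)^3$. Then $O(h;m)=\wt O(h,\phi_0;m)$ for every $h$ in the spherical Hecke algebra of $G(F)$ and every $m\in M(F)$.
\end{thm}

\begin{remark}
We do not prove all of Conjecture \ref{conj}. At the places in $S$ we transfer only test functions supported in the open cell, and we know that these suffice only at real places. This is why Theorem \ref{main} concerns level one, totally real fields and one implication. We also do not identify the local factors at $S$ in Theorem \ref{identity} with the canonical local periods.
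\end{remark}

\subsection{Sketch of the proof}
The comparison is modelled on the use of the Siegel--Weil formula and Shimizu's correspondence by Harris--Kudla \cite{HK}. For $\PGL_6$, its shape is also suggested by the dualities of class $\mathcal S$ theories \cite{CD}. The integrals $O$ are Kloosterman integrals with quaternionic entries. Fundamental lemmas of Kloosterman type have been proved by perverse sheaves \cite{Ng} and by Fourier analysis \cite{Ja,MW}, using matrix realizations of the groups. We argue differently.

Put $R=\cO[[s]]$. An integral over $G(\cO)$ is also an integral over $G(R)$, through evaluation at $s=0$. Let $\dS$ be the punctured spectrum of $R$. Almost every element of $G(R)$ maps $\dS$ into the complement of any given subset of codimension two. Away from codimension two, the quotient of $G$ by the kernels of the two generic characters is an explicit complete intersection. So one expects the orbital integral to be an explicit integral over its $\dS$-points, in which each simple root can be treated separately. Three things have to be checked.
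\begin{itemize}
\item The Jacobian of the quotient map is constant. This reduces to a quadratic identity among weights (\S\ref{sec-jac}).
\item Unipotent groups have non-trivial torsors on $\dS$, so the quotient has extra points. They contribute zero (\S\ref{sec-twist}), for the reason that makes the basic Whittaker sheaf clean in \cite{FGV}.
\item The explicit integrals converge absolutely (\S\ref{sec-conv}).
\end{itemize}
The two explicit integrals are then compared by a Gauss sum. The idea of passing to a generic locus by integrating over a deformation comes from Groechenig--Wyss--Ziegler \cite{GWZ}. Hecke operators are brought in through the Vinberg monoid, as for instance in \cite{WaZ}.

In \S\ref{sec-global}, one Hecke operator turns both trace formulas into matrix coefficients of $L^2$-spaces, in the spirit of \cite{LV}. We then project to a near equivalence class, without computing the continuous spectrum.

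\section{Notation and conventions}
We use the following throughout.
\begin{itemize}
\item $\sG$ is the simply connected cover of $G$. Both are pinned over $\mathbb Z$, with tori $\sT$ and $T$, Borel subgroups $B^\pm$, unipotent radicals $N^\pm$, Chevalley generators $e_\alpha,f_\alpha$ and root homomorphisms $x_{\pm\alpha}$. We use the same letters for corresponding parabolic subgroups of $G$ and $\sG$.
\item The set $\Sigma$ of simple roots contains a chain $\beta_1,\gamma_1,\beta_2,\gamma_2,\beta_3$ of type $A_5$. In type $D_6$ there is one more root $\delta_1$, joined to $\gamma_1$. In type $E_7$ there is also $\delta_2$, joined to $\delta_1$. We write $\sim$ for adjacency and put $I=\Sigma-\{\beta_1,\beta_2,\beta_3\}$.
\item $\lambda_\alpha$ is the fundamental weight of $\alpha$, $\xi_\alpha$ is a highest weight vector of its Weyl module, and $\xi_\alpha^*$ is the dual coordinate.
\item On a quaternion algebra, $\Nm$ is the norm and $(x,y)=\tr(x\bar y)$.
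\end{itemize}

\subsection{The groups}
Let $P=MU$ and $Q=LV$ be the standard parabolic subgroups whose Levi factors have simple roots $\{\beta_i\}$ and $\{\beta_i,\gamma_j\}$. Let $W$ be the standard module of the group $\SL_6$ attached to $L$, with basis $w_1,\dots,w_6$. Let $\Sp_6$ be the stabilizer of $w_1\wedge w_2+w_3\wedge w_4+w_5\wedge w_6$. We have $M=(\GL_2^3/\Gm)\times\prod_\delta\Gm$, the last coordinates being the roots $\delta$.

For $\alpha\in I$ define $\se_\alpha\in\Lie U$ and $\sff_\alpha\in\Lie U^-$ as follows. For $\gamma_j$ they are the identity matrices in the $2\times2$ blocks $(j,j+1)$ and $(j+1,j)$. For $\delta$ they are $e_\delta$ and $f_\delta$. The $L$-module generated by $f_\delta$ is $\wedge^2W$ or a line. Let $\wt\sff_\delta$ be its $\Sp_6$-invariant vector with $f_\delta$-coefficient $1$.

Define homomorphisms $u\mapsto u_\alpha$ on $U$ and $v\mapsto v_\delta$ on $V$ by
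\[u\,\sff_\alpha\xi_\alpha=\sff_\alpha\xi_\alpha+u_\alpha\xi_\alpha,\qquad v\,\wt\sff_\delta\xi_\delta=\wt\sff_\delta\xi_\delta+v_\delta\xi_\delta.\]
The transposed formula with $\se_\alpha$ defines $u_\alpha$ on $U^-$. Let $n_\alpha$, $\alpha\in\Sigma$, be the simple root coordinates on $N^-$. Composing the sum of the coordinates with an additive character $\psi$ gives characters $\psi_U$ of $U^\pm$, $\psi_V$ of $V$ and $\psi_N$ of $N^-$. They are the generalized Whittaker characters of even nilpotent orbits.

The stabilizer of $\psi_U$ in $M$ is the diagonal $\PGL_2$, and that of $\psi_V$ in $L$ is $\PGSp_6$. Twisting by the $\PGL_2$-torsor of $D$ gives $G_D$, $M_D$ and $H_D$. The representation $\rho$ is the minuscule one having the cocharacter $\diag(1,c,1,c,1,c)$ of $\PGSp_6$ as a weight.

\subsection{Orbital integrals}\label{sec-orb}
Let $F$ be a local field of characteristic zero. For a symmetric $3\times3$ matrix $e$, let $n(e)\in\Sp_6$ fix $w_2,w_4,w_6$ and send $w_{2j-1}$ to $w_{2j-1}+\sum_ie_{ij}w_{2i}$. The Weil representation $\omega$ of $\Sp_6(F)$ on $\mathcal S(D^3)$ satisfies
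\[\omega(n(e))\phi(\mu)=\psi\Big(\sum_ie_{ii}\Nm\mu_i+\sum_{i<j}e_{ij}(\mu_i,\mu_j)\Big)\phi(\mu),\qquad
\omega\Big(\prod_i\beta_i^\vee(z_i)\Big)\phi(\mu)=\frac{\phi(\mu/z)}{|z_1z_2z_3|^2}.\]
If $t\in T$ maps to $\diag(t_1,\dots,t_6)\in\PGL_6$ and $\Nm\mu_i=\beta_i(t)^{-1}$, put
\[[t,\mu]=\big(t_1\mu_1,t_3\mu_2,t_5\mu_3;(\delta(t))_\delta\big)\in M_D.\]
Every rational point of $M_D$ has this form, and the pair is unique up to $(t,\mu)\mapsto(t\prod\beta_i^\vee(z_i),\mu/z)$. For a Schwartz function $f'$ on $G_D(F)$, $f\in C_c^\infty(G(F))$ and $\phi\in\mathcal S(D^3)$, set
\begin{align*}
O(f';m)&=\int_{U^-\times U}f'(u'mu)\psi_U(u')\psi_U(u)\,du'\,du,\\
\wt O(f,\phi;[t,\mu])&=\prod_i|\Nm\mu_i|\int_{U^-\times V\times\Sp_6}f(utvg)\psi_N(u)\psi_V(v)\,\omega(g)\phi(\mu)\,du\,dv\,dg.
\end{align*}
The second integral depends only on $[t,\mu]$. In Theorem \ref{FL}, integral points have volume one.

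We say that $f'$ and $(f,\phi)$ \emph{match} if $O(f')=\wt O(f,\phi)$. The \emph{open cells} are $U^-M_DU\subset G_D$ and $N^-TV\Sp_6\subset G$. If $f$ is supported in its open cell, then $\wt O(f,\phi)$ is a Schwartz function on $M_D(F)$. Hence $(f,\phi)$ matches some $f'$ supported in the open cell.

\begin{remark}\label{basic}
Suppose that $F$ is $p$-adic, $D$ is split and $\psi(x)=\psi^0(dx)$, where $\psi^0$ has conductor $\cO$. Conjugation by central elements of $M$, $T$ and $L$ turns $\psi_U,\psi_N,\psi_V$ into the characters for $\psi^0$. The substitution $\mu\mapsto\mu\diag(d,1)$ does the same for $\omega$. These changes translate $m$ by a fixed element of $Z(M)\cdot\PGL_2$. So Theorem \ref{FL} remains true after its three test functions are translated and rescaled, in a way independent of $h$. We call the resulting matching data \emph{attached to $h$}, and \emph{basic} if $h$ is the unit.
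\end{remark}

\subsection{The Vinberg monoid}\label{sec-vin}
We refer to \cite{Vi,BK,Zh}. Let $\cX$ be the non-degenerate locus of the Vinberg monoid of $\sG$. It is quasi-affine, carries an action of $\sG^2\times\sT$, and acts on the fundamental Weyl modules.
\begin{itemize}
\item There is a smooth map $b=(b_\alpha):\cX\to\mathbf A^\Sigma$ whose fibres are $\sG^2$-orbits. In characteristic zero, the Lie algebra of each stabilizer is Lagrangian in $\fg\oplus\fg$ for the difference of the Killing forms.
\item $b^{-1}(\Gm^\Sigma)$ is the group $(\sT\times\sG)/Z(\sG)$, which maps onto $G$. The torus $\sT$ acts freely, and $\cX/\sT$ is the wonderful compactification of $G$.
\item The locus where all $\Delta_\alpha=\langle\xi^*_\alpha,x\xi_\alpha\rangle$ are invertible is $N^-\times\ov T\times N^+$. The functions $(\Delta_\alpha,b_\alpha)$ identify $\ov T$ with $\Gm^\Sigma\times\mathbf A^\Sigma$.
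\end{itemize}
Given $\Delta=(\Delta_\alpha)_{\alpha\in I}$ and $b$, let $t(\Delta,b)\in\ov T$ have these coordinates and $\Delta_{\beta_i}=1$. Put
\[p_\alpha=b_\alpha\prod_{\alpha'\in I,\ \alpha'\sim\alpha}\Delta_{\alpha'}\quad(\alpha\in\Sigma),\qquad a_i=p_{\beta_i}.\]
On $t(\Delta,b)$ we have $\beta_i^{-1}=a_i$, and $\alpha^{-1}=p_\alpha/\Delta_\alpha^2$ for $\alpha\in I$.

\section{Integration over a punctured surface}
In this section and the next, $F$, $\cO$ and $\psi$ are as in Theorem \ref{FL}. Let $\varpi$ be a uniformizer and $q$ the order of the residue field. Let $R=\cO[[s]]$, with maximal ideal $\fm$ and fraction field $\KK$. Put $\bS=\operatorname{Spec}R$ and $\dS=\bS-\{\fm\}$. The closed points $w$ of $\dS$ are the primes of height one. Functions on $\dS$ extend to $\bS$ and vector bundles on $\dS$ are free. Torsors under split reductive groups extend to $\bS$ by \cite[Theorem 6.13]{CS}, so they are trivial by Lang's theorem and Hensel's lemma. We write $\EE$ for the average over a compact group or one of its cosets.

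\subsection{Canonical measures}
If $Y$ is smooth over $\dS$ and $y\in Y(\dS)$, let $T_y$ be the free $R$-module of sections of $y^*T_{Y/\dS}$.

\begin{lem}\label{measure}
For each smooth quasi-affine $\dS$-scheme $Y$ there is a measure $\vol_Y$ on $Y(\dS)$, equal to the Haar probability measure when $Y$ is an affine space, with the following properties.
\begin{enumerate}
\item A smooth morphism $p:Y\to Y'$ is open on sections, and
\[\int f\,d\vol_Y=\int\Big(\int f(y)\,|\coker(T_y\to T_{y'})|\,d\vol_{p^{-1}(y')}(y)\Big)d\vol_{Y'}(y').\]
In particular, isomorphisms preserve these measures.
\item If $Y$ is a split reductive group and $Z\subset Y$ is closed of codimension at least two, then almost every section avoids $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Give finite free $R$-modules the $\fm$-adic norm. By Artin--Rees, an injective linear map changes norms by a bounded factor. A linear map $d$ with finite cokernel has a bounded additive section near $0$. Indeed, choose linear maps with $dh_1=s^n$ and $dh_2=\varpi^n$. Write a small vector as $s^nv_1+\varpi^nv_2$ with $\deg_sv_2<n$, and send it to $h_1v_1+h_2v_2$.

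Realize $Y$ as an open subscheme of $\{E=0\}\subset\mathbf A^N_R$, where $E=(E_1,\dots,E_c)$. Then $Y(\dS)$ is open in the zero set of $E$ in $R^N$. Let $A$ be a matrix whose rows generate the relations among the $E_i$. Fix $y$. By smoothness, $dE_y:R^N\to\ker A(y)$ has finite cokernel, and its kernel is $T_y$. The sections above give, near $0$, bounded additive projections $R^N\to T_y$ and $\mathrm{pr}:R^c\to\ker A(y)$. For $y'$ near $y$, the vector
\[A(y)E(y')=(A(y)-A(y'))E(y')\]
is small compared with $E(y')$. So $E(y')=0$ is equivalent to $\mathrm{pr}\,E(y')=0$. By the contraction principle, $Y(\dS)$ is near $y$ the graph of a map with small Lipschitz constant, defined near $0\in T_y$. We transport the Haar probability measure of $T_y$ to this graph.

Apply the same argument to $dE_{y'}$ for a nearby section $y'$. It shows that a basis of $T_y$ has a small perturbation which spans an open submodule of $T_{y'}$. A free submodule of finite index in a free module is the whole module, so the perturbation is a basis. In these bases, a change of chart is a translation plus a contraction. Such a map is an isometry and preserves Haar measure. Hence the local measures glue.

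In charts, a smooth morphism is its derivative plus a map with small Lipschitz constant. Using a bounded section of the derivative, one makes it linear by an isometry of the source. Then (1) is Fubini's theorem for compact abelian groups.

For (2) we follow \cite{Po}. Covering $Y$ by translates of the big cell, we may take $Y=\mathbf A^d$ and use induction on $d$. Project to $\mathbf A^{d-1}$. The image of $Z$ is not dense, and the locus over which $Z$ contains the whole fibre has codimension at least two. So almost every $x\in R^{d-1}$ avoids that locus and meets the image of $Z$ at only finitely many $w$. At each of these, the last coordinate has to avoid finitely many classes modulo $w$, which form a null set.
\end{proof}

If $Y$ is open in $\{E=0\}$ and $E:\mathbf A^N\to\mathbf A^c$ is submersive along $Y$, put
\[\nu=|\coker(dE:R^N\to R^c)|\cdot\vol_Y.\]
This is the measure $\delta(E)\,dx$. By Lemma \ref{measure}(1) and the snake lemma, it can be computed by solving the equations one after another.

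\subsection{Residues}
The group $H^1(\dS,\cO_{\dS})$ is the cokernel of $\KK\to\bigoplus_w\KK/R_w$. By a \emph{polar part} we mean an element $e=(e_w)$ of this sum which vanishes at $(s)$ and $(\varpi)$. The complement of a point in $\dS$ is affine, so every class is represented by a polar part supported at any prescribed $w\ne(s),(\varpi)$. For $r\in R$ put
\[[e,r]=\psi\Big(-\sum_w\tr_{k(w)/F}\Res_w\frac{e_wr\,ds}{s}\Big).\]
If $d$ is a distinguished polynomial, the sum of all residues of $r\,ds/d$ lies in $\cO$, and this linear form makes $R/d$ self-dual. Hence
\begin{equation}\label{res}
[f,r]=\psi(f(0)r(0))\quad\text{if $f\in\KK$ is regular at $(s)$ and $(\varpi)$,}
\end{equation}
and the pairing identifies $H^1(\dS,\cO_{\dS})$ with the Pontryagin dual of $sR$.

\subsection{Euler characteristics}\label{sec-GS}
For a bounded exact complex $C$ of vector bundles on $\dS$, let $\chi(C)$ be the alternating sum of the lengths of the cohomology of its complex of global sections.

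For $Z$ closed in a regular scheme $Y$, let $F^iK_0^Z(Y)$ be the filtration by codimension of support. By Gillet--Soul\'e \cite[\S5]{GS}, \emph{pull-back along a morphism of regular schemes of finite dimension preserves $F^iK_0^Z\otimes\mathbb Q$}. If $Z$ has codimension at least two, then a complex which is exact off $Z$ lies in $F^3$ exactly when it has multiplicity zero along each component of codimension two. Here the multiplicity is the alternating sum of the generic lengths of the cohomology.

\section{The fundamental lemma}\label{sec-FL}
Fix $\eta\in C_c^\infty(M(F))$. Define functions on the two open cells by
\begin{align*}
\Phi(u'mu)&=\psi_U(u')\psi_U(u)\eta(m),\\
\wt\Phi(ntvg)&=\psi_N(n)\psi_V(v)\int_{\Nm\mu_i=\beta_i(t)^{-1}}\omega(g)\phi_0(\mu)\,\eta([t,\mu])\,d\mu.
\end{align*}
Here $d\mu$ is the fibre measure of the norm maps. It is $\prod|\Nm\mu_i|$ times a Haar measure of $\SL_2^3$. The formulas for $\omega$ show that $\wt\Phi$ is well defined. On both cells, the Haar measure of $G$ is $\delta_P$ times the product measure. So, up to constants, $\int h\Phi$ and $\int h\wt\Phi$ are the integrals of $O(h)$ and $\wt O(h,\phi_0)$ against $\eta\delta_P$. Both orbital integrals are locally constant, and both equal $1$ when $h$ is the unit and $m=1$. It is therefore enough to prove
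\begin{equation}\label{goal}
\int h\Phi=c\int h\wt\Phi
\end{equation}
with $c$ independent of $h$ and $\eta$. From now on, objects attached to the second integral carry a tilde.

\subsection{Two quotients}
For $x\in\cX$, let $\mu_i$ be the $2\times2$ block of $x$ on the span of $\xi_{\beta_i}$ and $f_{\beta_i}\xi_{\beta_i}$. For $\alpha\in I$ put
\[y_\alpha=\begin{pmatrix}\Delta_\alpha&r^+_\alpha\\ r^-_\alpha&\Delta'_\alpha\end{pmatrix}
=\begin{pmatrix}\langle\xi_\alpha^*,x\xi_\alpha\rangle&\langle\xi_\alpha^*,x\sff_\alpha\xi_\alpha\rangle\\ \langle\xi_\alpha^*,\se_\alpha x\xi_\alpha\rangle&\langle\xi_\alpha^*,\se_\alpha x\sff_\alpha\xi_\alpha\rangle\end{pmatrix}.\]
If $x$ maps to $u'mu\in G$, then $m=[t(\Delta,b),\mu]$, $u'_\alpha=r_\alpha^-/\Delta_\alpha$ and $u_\alpha=r^+_\alpha/\Delta_\alpha$. Evaluating at such points gives a variant of the Fomin--Zelevinsky identity \cite{FZ}:
\begin{equation}\label{eqs}
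\Nm\mu_i=a_i,\qquad\det y_\alpha=c_\alpha,\qquad\text{where}\quad c_{\gamma_j}=p_{\gamma_j}\cdot(\mu_j,\mu_{j+1}),\quad c_\delta=p_\delta.
\end{equation}
Let $\cY$ be the scheme over $\mathbf A^\Sigma$ defined by these equations. The map $p:\cX\to\cY$ is invariant under the subgroup $\Gamma\subset U^-\times U$ on which all the coordinates $u_\alpha$ vanish.

In the second case, define $y_\delta$ with $\wt\sff_\delta$ in place of $\sff_\delta$. Let $\wt\xi_{\gamma_j}$ be the $\Sp_6$-invariant vector with $\xi_{\gamma_j}$-coefficient $1$ in the $L$-span $\wedge^{2j}W$ of $\xi_{\gamma_j}$. Put
\[\Delta_\gamma=\langle\xi^*_\gamma,x\wt\xi_\gamma\rangle,\qquad r^-_\gamma=\langle\xi_\gamma^*,e_\gamma x\wt\xi_\gamma\rangle.\]
Again $\det y_\delta=p_\delta$. Let $\wt\cY$ be the scheme with coordinates $(\Delta_\gamma,r^-_\gamma,y_\delta)$ and these equations. The map $\wt p:\cX\to\wt\cY$ is invariant under
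\[\wt\Gamma=N'\times V'\Sp_6,\qquad N'=\{n\in N^-:n_\alpha=0\ \forall\alpha\in I\},\quad V'=\{v\in V:v_\delta=0\ \forall\delta\}.\]

Let $\wt\cY^\circ$ be the open set where at most one of the functions $\Delta_\alpha,b_\alpha$ vanishes and all $(\Delta_\gamma,r^-_\gamma)\ne0$. Let $\cY^\circ$ be the part of its preimage in $\cY$ where all $\mu_i\ne0$. The equations are submersive on these open sets.

\begin{lem}\label{quot}
There are invariant open sets $\cX^\circ,\wt\cX^\circ\subset\cX$ such that:
\begin{enumerate}
\item their complements have codimension at least two in each fibre of $b$ over $\Gm^\Sigma$, and they meet each fibre on which only one $b_\alpha$ vanishes;
\item $p:\cX^\circ\to\cY^\circ$ is a $\Gamma$-torsor;
\item $\wt p:\wt\cX^\circ\to\wt\cY^\circ$ is smooth and surjective, and its fibres are $\wt\Gamma$-orbits with stabilizer $\Ga^3$.
\end{enumerate}
\end{lem}
\begin{proof}
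Let $\cX'$ be the union of the orbits of $P^-\times P\times\sT$ of codimension at most one. Put $\cX^\circ=\cX'\cap p^{-1}(\cY^\circ)$. The locus in $\cX'$ where no $\Delta_\alpha$ vanishes is open in
\[U^-\times\{(\Delta,\mu,b):\mu_i\neq0,\ \Nm\mu_i=a_i\}\times U,\]
and (2) is clear there. Near $\Delta_\alpha=0$, the unipotent factors outside the Levi subgroup generated by $M$ and $\alpha$ split off in the same way. For $\alpha=\delta$, what remains is the matrix $y_\delta$ itself. For $\alpha=\gamma_j$ it is, up to the torus, a matrix $\mat ABCE\in\SL_4$, with
\[\Delta=\det A,\quad\mu_j=A,\quad\mu_{j+1}=\Delta E-C\bar AB,\quad r^+=\tr(\bar AB\,\sff),\quad r^-=\tr(\se\, C\bar A).\]
On $\cX'\cap\{\Delta=0\}$, the pair $(\mu_j,\mu_{j+1})$ runs through all pairs of matrices of rank one, and these form one orbit of $M\times M$. Taking $A=\diag(1,0)$, one reads off the following.
\begin{itemize}
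\item The fibre over a pair is a single orbit under $U^-\times U$ and conjugation by the centre of $M$. The latter acts by $(r^+,r^-)\mapsto(zr^+,r^-/z)$, and the former adds multiples of $r^\pm$ to $\Delta'$.
\item The stabilizer in $U^-\times U$ is the line spanned by $(C\bar A,\bar AB)$. The $\gamma_j$-coordinates of this vector are $(r^-,r^+)$.
\end{itemize}
So where $(r^+,r^-)\ne0$, the group $\Gamma$ acts freely and $p$ is smooth of relative dimension $\dim\Gamma$. Where $r^-\neq0$, it is also transitive on the fibres. This gives (1) and (2) in the first case.

Let $Z$ be the connected centre of $L\subset\sG$. Let $\wt\cX^\circ$ be the union of the orbits of $B^-\times VZ\Sp_6\times\sT$ of codimension at most one. By the Bruhat decomposition and the classification of flags in a symplectic space, these are the open orbit, one orbit in each divisor $b_\alpha=0$, and the orbits of the reflections $s_\alpha$, $\alpha\in I$. Where no $\Delta_\alpha$ vanishes, $\wt p$ has the section
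\begin{equation}\label{section}
x_y=\prod_{\alpha\in I}x_{-\alpha}(r_\alpha^-/\Delta_\alpha)\cdot t(\Delta,b)\cdot\prod_\delta x_\delta(r^+_\delta/\Delta_\delta).
\end{equation}
Its $\wt\Gamma$-orbit does not depend on the order of the factors. Near $\Delta_\alpha=0$, put the $\alpha$-factors next to $t(\Delta,b)$. For $\alpha=\delta$, the three middle factors give the matrix $y_\delta$, so the section is regular. For $\alpha=\gamma_j$, insert $x_\alpha(\epsilon_j)$ after $t(\Delta,b)$, where
\[\epsilon_j=-p_\alpha/(r^-_\alpha\Delta_\alpha).\]
The three middle factors then give $\mat{\Delta}{-p/r^-}{r^-}{0}$, which is regular. The insertion preserves the $\wt\Gamma$-orbit. Indeed $x_\alpha(\epsilon_j)\in[N^-,N^-]\,n(e)$, where the only non-zero entries of $e$ are $e_{j,j+1}=e_{j+1,j}=\epsilon_j$.

The stabilizer of $t(\Delta,b)$ in $N^-\times V\Sp_6$ consists of the pairs
\begin{equation}\label{stab}
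\Big(\prod_ix_{-\beta_i}(a_ie_{ii}),\ n(e)\Big),\qquad e\text{ diagonal}.
\end{equation}
The stabilizer of $s_\alpha$ has one more additive factor, on which $n_\alpha$ is a coordinate. So the stabilizer in $\wt\Gamma$ is $\Ga^3$ in all cases, and our local sections meet every $\wt\Gamma$-orbit. Smoothness follows by counting dimensions.
\end{proof}

All the elements $n(e)$ fix $w_{2i}$. Hence there are $\wt\Gamma$-equivariant maps $\ell_i:\wt\cX^\circ\to W$ equal to $w_{2i}$ on the local sections. They extend to $\cX$ by normality, and $\ell_i$ has weight $\lambda_{\beta_i}$ under $\sT$. The stabilizer of a point projects isomorphically onto the group of transvections along $\ell_1,\ell_2,\ell_3$.

\subsection{Jacobians}\label{sec-jac}
Let $T_b$ be the relative tangent bundle of $b$. On $\cX$ we have complexes
\[C:\ \Lie\Gamma\to T_b\xrightarrow{dp}\cO_\cX^{N}\xrightarrow{dE}\cO_\cX^{c},\qquad
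\wt C:\ \cO_\cX^3\to\Lie\wt\Gamma\to T_b\xrightarrow{d\wt p}\cO_\cX^{\wt N}\xrightarrow{d\wt E}\cO_\cX^{\wt c}.\]
Here $T_b$ is in degree $0$. The last two terms correspond to the coordinates and the equations of the quotient, and $\cO_\cX^3$ is the Lie algebra of the stabilizer. Let $C_W:\cO_\cX^3\to W\otimes\cO_\cX\to\cO_\cX^3$ be given by the $\ell_i$ and their transposes, with $W$ in degree $0$. Let $K_\gamma$ be the Koszul complex of $(\Delta_\gamma,r^-_\gamma)$, in degrees $-2,-1,0$. Put
\[\wh C=\wt C\oplus C_W\oplus C_W\oplus K_{\gamma_1}\oplus K_{\gamma_2}.\]
The complexes $C$ and $\wh C$ are exact on $\cX^\circ$ and $\wt\cX^\circ$ respectively.

\begin{lem}\label{mult}
The complexes $C$ and $\wh C$ have multiplicity zero along every subvariety of codimension two.
\end{lem}
\begin{proof}
They are exact in codimension one on the special fibre, so we may work over $\ov F$.

The definition of $C$ makes sense for arbitrary non-zero matrices $\se_\gamma,\sff_\gamma$, with $\tr(\se\mu_{j+1}\sff\bar\mu_j)$ in place of $(\mu_j,\mu_{j+1})$. The proof of Lemma \ref{quot} shows that $C$ is then exact on $\cX'$ outside the loci $\Delta_\gamma=r^+_\gamma=r^-_\gamma=0$, which have codimension three. Since $\cX'$ does not depend on the parameters, \S\ref{sec-GS} shows that the multiplicities do not either. So we may take $\se_\gamma=e_\gamma$ and $\sff_\gamma=f_\gamma$. Then $C$ is equivariant under $B^-\times B^+\times\sT$, while $\wh C$ is equivariant under $B^-\times VZ\Sp_6\times\sT$.

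Let $(t_1,t_2,z)$ be a variable in the Lie algebra of the maximal torus of either group. Let $\sigma$ denote the alternating sum of the squares of the weights, and let $\kappa$ be the Killing form. We claim that the terms other than $T_b$ satisfy
\begin{equation}\label{sigma}
\sigma=-\tfrac12\big(\kappa(t_1)+\kappa(t_2)\big).
\end{equation}
The matrix $y_\alpha$, or $\mu_i$ for $\alpha=\beta_i$, has weights $d,\ d+u,\ d+u',\ d+u+u'$, where $u=-\alpha(t_1)$ and $u'=\alpha(t_2)$. Its equation has weight $2d+u+u'$. Together they contribute $-u^2-u'^2$. For $C$, the non-simple roots are supplied by $\Lie\Gamma$, and \eqref{sigma} follows.

For $\wh C$, let $d$ and $d-\gamma(t_1)$ be the weights of $\Delta_\gamma$ and $r^-_\gamma$. These coordinates and $K_\gamma$ contribute
\[-d^2-(d-\gamma(t_1))^2+2d(d-\gamma(t_1))=-\gamma(t_1)^2.\]
Together with $N'$, $V'$ and the $y_\delta$, this accounts for all the roots of $N^-$ and of $V$. Let $\pm x_i$ be the weights of $W$, and let $\pm l_i$ be those of the outer terms of $C_W$. Then $\mathfrak{sp}_6$, the stabilizer and the two copies of $C_W$ contribute
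\[-16|x|^2+4|l|^2+2\big(2|x|^2-2|l|^2\big)=-12|x|^2.\]
This is minus the sum of the squares of the positive roots of $L$, so \eqref{sigma} holds again.

Both groups have finitely many orbits on $\cX$. Each orbit contains a point $x=wtw'$, with $t\in\ov T$ and $w,w'$ in the Weyl group. In the second case this holds because each $\Sp_6$-orbit of flags contains a coordinate flag. Let $T_x$ be the identity component of the stabilizer of $x$ in the maximal torus. The weights on the normal space to the orbit are roots evaluated at $t_1$ or $t_2$, or are of the form $\alpha(z)$ with $b_\alpha(x)=0$. None of them vanishes on $T_x$, since no root vanishes on the maximal torus of $Z\Sp_6$.

By the Lagrangian property in \S\ref{sec-vin}, the fibre of $T_b$ at $x$ has $\sigma=\frac12(\kappa(t_1)+\kappa(t_2))$ on $T_x$. So the fibre of the whole complex has $\sigma=0$. Suppose that the orbit has codimension two, with normal weights $n_1,n_2$ and multiplicity $m$. Restrict to a $T_x$-stable transversal slice. The character of the fibre is the character of the cohomology times $(1-e^{-n_1})(1-e^{-n_2})$. Its quadratic term is $mn_1n_2$, so $m=0$.
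\end{proof}

Now fix $b\in R^\Sigma$ with squarefree, pairwise coprime entries prime to $s\varpi$. Let $X$, $X^\circ$, $Y^\circ$, $\wt X^\circ$, $\wt Y^\circ$ be the pull-backs of our schemes along $b:\dS\to\mathbf A^\Sigma$. The orbits of $\sG^2(R)$ on $X(\dS)$ are open and compact, and $\vol_X$ is invariant.

Let $\tau$ be a torsor on $\dS$ under $\Gamma$ or $\wt\Gamma$. Trivialize the induced $\sG^2$-torsor. Then $\tau$ becomes a section of $\sG^2/\Gamma$ or $\sG^2/\wt\Gamma$, represented locally by pairs $(g^-,g^+)$. The twist $X_\tau$ is identified with $X$, its point $x$ being represented locally by $(g^-)^{-1}xg^+$. By Lemmas \ref{measure}(2) and \ref{quot}(1), almost every $x\in X(\dS)$ lies in $X^\circ_\tau$, or in $\wt X_\tau^\circ$. For such $x$, let $\chi_\tau(x)$ be the Euler characteristic of the pull-back of the twist of $C$, or of $\wh C$.

\begin{lem}\label{jac}
\begin{enumerate}
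\item $\chi_\tau$ is constant on each $\sG^2(R)$-orbit.
\item For trivial $\tau$, the two complexes give the same function $\chi(x)$. It is unchanged when $x$ is multiplied by an element of the torus $\ov T(R)^\times$, which rescales $b$ by units.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Pull the twisted complex back to $\sG^2\times\dS$ by an orbit map. Its terms come from bundles on $\dS$, so they are free. Hence it extends to a complex of free modules on $\sG^2\times\bS$, which is exact in codimension one. By Lemma \ref{mult} and \S\ref{sec-GS}, its class modulo $F^3$ is a multiple $m$ of the closed fibre. Pulling back along a section gives $\chi_\tau=m$.

(2) The complexes descend to the projective scheme $\cX/\sT$. After blowing up closed points, $x$ extends to a map $x':\bS'\to\cX/\sT$ from a regular surface. For a bundle $\mathcal E$ on $\bS'$, let $\varepsilon(\mathcal E)$ be the Euler characteristic of the cone of $R\Gamma(\bS',\mathcal E)\to H^0(\dS,\mathcal E)$. The pull-back of either complex to $\bS'$ lies in $F^3=0$, so its hypercohomology has Euler characteristic zero. Thus $\chi(x)$ is the alternating sum of the numbers $\varepsilon$ of its terms.

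The terms other than $T_b$ are sums of line bundles $\cO(E_\lambda)$, where the exceptional divisor $E_\lambda$ is linear in the $\sT$-weight $\lambda$. By Riemann--Roch, $\varepsilon(\cO(E_\lambda))$ is a quadratic polynomial in $\lambda$ without constant term. For both complexes the alternating sum of these weights is $-2\sum_\alpha\lambda_\alpha$. The alternating sum of their squares is zero, by \eqref{sigma} at $t_1=t_2=0$. So both complexes give the same expression in terms of $x'$, and this expression is invariant under $\ov T(R)^\times$.
\end{proof}

Let $h_b$ be the push-forward of $q^{\chi}\vol_X$ under $x\mapsto x(0)\in G(F)$. It is a positive measure, bi-invariant under the image $\sK$ of $\sG(\cO)$. By Lemma \ref{jac}(2),
\begin{equation}\label{hb}
h_{b\theta}=h_b\qquad\text{for }\theta\in(1+sR)^\Sigma.
\end{equation}
Its support contains $\sK\,t(1,b(0))\,\sK$. Since $x(0)$ acts integrally on the Weyl modules, the rest of the support lies in finitely many double cosets which are smaller in the dominance order.

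We shall see that $h_b$ is finite. Every tuple of non-zero elements of $\cO$ occurs as $b(0)$: take $b_\alpha=b_\alpha(0)+u_\alpha s$ with suitable $u_\alpha\in\cO^\times$. So the $h_b$ span the Hecke algebra of $\sK$, and it suffices to prove \eqref{goal} for them.

\subsection{Twisted forms}\label{sec-twist}
Let $\cZ$ and $\wt\cZ$ be the sets of isomorphism classes of $\dS$-points of the stacks $[X^\circ/\Gamma]$ and $[\wt X^\circ/\wt\Gamma]$. Thus
\[\cZ=\bigsqcup_\tau X_\tau^\circ(\dS)/\Gamma_\tau(\dS),\]
and similarly for $\wt\cZ$. By Lemma \ref{quot}, $\cZ=Y^\circ(\dS)$, which carries the measure $\nu$. We discard the null set on which some $\Delta_\alpha$ is not squarefree or not prime to $s\varpi$.

Over $y\in\wt Y^\circ(\dS)$, the local sections in Lemma \ref{quot} glue to a point of $\wt\cZ$. The other points over $y$ are its twists by $\Ga^3$-torsors. So a point of $\wt\cZ$ is a pair $(y,e)$, where $e$ is a symmetric matrix of polar parts such that
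\begin{itemize}
\item $e_{j,j+1}$ is the polar part of $\epsilon_j$ along $\Delta_{\gamma_j}=0$, and $e_{13}=0$;
\item the $e_{ii}$ represent arbitrary classes in $H^1(\dS,\cO_{\dS})$.
\end{itemize}
The associated symplectic bundle $W_e\subset W\otimes\KK$ has local lattices $n(e_w)(W\otimes R_w)$. The projection of $H^0(\dS,W_e)$ to the coordinates $w_1,w_3,w_5$ is
\[\Lambda_e=\{v\in R^3:ev=0\text{ in }H^1(\dS,\cO_{\dS})^3\}.\]
Put $J_\gamma=(\Delta_\gamma,r^-_\gamma)$. Then $q^{\chi(C_W)}=|R^3/\Lambda_e|^{-1}$ and $q^{\chi(K_\gamma)}=|R/J_\gamma|$. We give $\wt\cZ$ the measure
\[\wh\nu=|R^3/\Lambda_e|^{-2}\prod_\gamma|R/J_\gamma|\cdot\big(\nu\times\text{counting measure}\big).\]
Apply Lemma \ref{measure}(1) to the quotient map and to the orbit maps. It shows that the push-forward of $\vol_X$ to the part of $\cZ$ or $\wt\cZ$ indexed by $\tau$ is
\begin{equation}\label{push}
\vol(\Gamma_\tau(\dS))\,q^{-\chi_\tau}\,\nu\qquad\text{or}\qquad\vol(\wt\Gamma_\tau(\dS))\,q^{-\chi_\tau}\,\wh\nu.
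\end{equation}

We regard $\Phi$ as a function on $\cZ$ by evaluating it at $g^-(0)^{-1}x(0)g^+(0)$. Explicitly,
\begin{equation}\label{Phi}
\Phi=\psi_0\cdot\prod_\gamma\psi\Big(\frac{r^+_\gamma(0)}{\Delta_\gamma(0)}\Big)\,\eta([t_0,\mu(0)]),\qquad
\psi_0=\psi\Big(\sum_{\alpha\in I}\frac{r^-_\alpha(0)}{\Delta_\alpha(0)}+\sum_\delta\frac{r^+_\delta(0)}{\Delta_\delta(0)}\Big),
\end{equation}
where $t_0=t(\Delta(0),b(0))$.

In the second case, the $\Ga$-torsor induced by $n_{\beta_i}$ has class $a_ie_{ii}$, by \eqref{stab}. Let $\wt\cZ_0$ be the set where these three classes vanish. This is a condition on $\tau$ alone. For such $\tau$ we trivialize the three $\Ga$-torsors and the $\Sp_6$-torsor. This reduces $\tau$ to $[N^-,N^-]\times V'$, whose $F$-points fix $\wt\Phi$. So $\wt\Phi$ defines a function on $\wt\cZ_0$ in the same way, independently of the trivializations. Choose $g\in\Sp_6(\KK)$ with $g(W\otimes R)=H^0(\dS,W_e)$. Then \eqref{section}, \eqref{stab} and \eqref{res} give
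\begin{equation}\label{tPhi}
\wt\Phi=\psi_0\cdot\prod_i[e_{ii},-a_i]\int_{\Nm\mu_i=a_i(0)}\omega(g(0))\phi_0(\mu)\,\eta([t_0,\mu])\,d\mu.
\end{equation}

\begin{prop}\label{clean}
There are constants $c,\wt c>0$, independent of $b$ and $\eta$, such that
\[\int_{\cZ}\Phi\,d\nu=c\int\Phi\,dh_b,\qquad\int_{\wt\cZ_0}\wt\Phi\,d\wh\nu=\wt c\int\wt\Phi\,dh_b,\]
provided that the left-hand sides converge absolutely.
\end{prop}
\begin{proof}
By \eqref{push} and Lemma \ref{jac}(2), the trivial torsor contributes the right-hand side. Fix another $\tau$ and an orbit $\sG^2(R)x$. By Lemma \ref{jac}(1), their contribution is a multiple of
\[\EE_{k_1,k_2\in\sG(\cO)}\ \Phi\big(g^-(0)^{-1}k_1x(0)k_2\,g^+(0)\big).\]
Suppose that this is non-zero. We show that the right-hand factor of $\tau$ is trivial.

Write $g^+(0)\in\sG(\cO)\,m\,U(F)$, and let $\val m$ be the valuation of $m$, a rational cocharacter of the centre of $M$. Since $\Phi$ is $\psi_U$-equivariant on the right, $\psi_U$ is trivial on $m^{-1}U(\cO)m$. So $\Ad(m)\sff_\alpha$ is integral for all $\alpha\in I$. Taking determinants gives $\langle\alpha,\val m\rangle\le0$. Fundamental weights are non-negative combinations of simple roots, so $\langle\lambda_\alpha,\val m\rangle\le0$.

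On the other hand, $g^+\xi_\alpha$ is a section of the Weyl module over $\dS$, hence over $\bS$. Its value at $s=0$ is $\lambda_\alpha(m)$ times a primitive vector. So $\lambda_\alpha(m)$ is a unit, and $g^+\xi_\alpha$ does not vanish at $\fm$. It follows that our section of $\sG/[P,P]$ extends to $\bS$. The quotient of $\sG$ by the right-hand factor of $\Gamma$ is affine over $\sG/[P,P]$, so the section of this quotient extends too. Thus the torsor extends to $\bS$ and is trivial.

The same argument applies to $U^-$, to $N^-$, and to $V$ with the Pfaffian in place of the determinant.
\end{proof}

\subsection{Comparison}
For $\mu\in M_2(R)^3$ put $[e,\mu]=\prod_i[e_{ii},\Nm\mu_i]\prod_{i<j}[e_{ij},(\mu_i,\mu_j)]$.

\begin{lem}\label{gauss}
With $g$ as in \eqref{tPhi},
\[|R^3/\Lambda_e|^{-2}\,\omega(g(0))\phi_0(\mu^0)=\phi_0(\mu^0)\,\EE_{\mu(0)=\mu^0}[e,\mu],\qquad|R^3/\Lambda_e|^{-2}=\EE_{\mu}[se,\mu].\]
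Moreover, $\wt\Phi$ is bounded on $\wt\cZ_0$.
\end{lem}
\begin{proof}
Let $v_i,u_i$ be the rows of $\mu_i$, so that $\Nm\mu_i=\langle v_i,u_i\rangle$ is a perfect pairing and $[e,\mu]=[ev,u]$. The representation $\omega$ is the partial Fourier transform of the linear action on $W\otimes F^2$. With $\Omega=g(0)(W\otimes\cO^2)$, this means that
\[\omega(g(0))\phi_0(v^0,u^0)=\int1_\Omega(v^0,v^*)\,\psi\langle v^*,u^0\rangle\,dv^*.\]
This vanishes unless $v^0$ and $u^0$ are integral. The average of $[ev,u]$ over all $u$ with $u(0)=u^0$ vanishes unless $v\in\Lambda_e^2$. In that case $v$ lifts to $(v,v^*)\in g(W\otimes R^2)$, and $[ev,u]=\psi\langle v^*(0),u^0\rangle$ by \eqref{res}. The Haar probability measure of $g(W\otimes R^2)$ pushes forward to those of $\Lambda_e^2$ and of $\Omega$, and $\Omega$ has volume one. This gives the first formula. The second follows by averaging over $u$ first.

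Let $\Lambda=\Lambda_e(0)$ have index $d$ in $\cO^3$. Since $\Omega$ is self-dual, $|\omega(g(0))\phi_0|$ is $d^2$ times the characteristic function of $\Lambda^2\times\Lambda^2$. On the support of $\wt\Phi$ the $|a_i(0)|$ are bounded below, hence so are the $|v_i|$. So for fixed $v$, the image of $\Lambda^2$ under $u\mapsto(\langle v_i,u_i\rangle)_i$ has volume $\gg d^{-1}$. Therefore $\Lambda^2\times\Lambda^2$ meets the domain of integration in \eqref{tPhi} in measure $\ll d^{-3}$, and $|\wt\Phi|\ll d^{-1}$.
\end{proof}

For $r\in R^3$, let $\nu_r$ be the measure $\nu$ on the $\dS$-points of $\{\mu_i\ne0,\ \Nm\mu_i=r_i\}$. The $F$-algebras $(R/a_i)[1/\varpi]$ and $(R/a_is)[1/\varpi]$ are products of fields. By Weil \cite{We}, the push-forward of a Schwartz measure under a non-degenerate quadratic form in four variables has a continuous density. This density is the integral over the non-zero points of the fibre. So for a locally constant function of $\mu$, the push-forwards under the norms modulo $a_is$ and modulo $a_i$ have continuous densities.

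By Lemma \ref{measure}(1), the first density at $a$ is the integral against $\EE_\theta\,\nu_{a\theta}$, where $\theta\in(1+sR)^3$. The second density at $0$ is the integral against a measure $\nu^*\ge\int_{R^3}\nu_{a\theta}\,d\theta$.

Put
\[d(\Delta,c)=\int_R|R/(\Delta,r)|\,1_{(\Delta,r)}(c)\,dr.\]
This is the $\nu$-mass of the solutions of $\Delta\Delta'-r^-r^+=c$ with $\Delta$ fixed. We postpone the proof of the following estimate.

\begin{lem}\label{finite}
For every $n$,
\[\mathcal M=\int_{\val\Delta_\alpha(0)\le n}\int\prod_{\alpha\in I}d(\Delta_\alpha,sc_\alpha)\,d\nu^*(\mu)\,d\Delta<\infty.\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{FL}]
Choose $n$ so that $\val\Delta_\alpha(0)\le n$ on the supports of $\Phi$ and $\wt\Phi$. For $c\in R$, let $\vartheta_\gamma(c)$ be the pairing of $c$ with the polar part of $-1/(r^-_\gamma\Delta_\gamma)$ along $\Delta_\gamma=0$. The off-diagonal factor of $[e,\mu]$ is then $\prod_\gamma\vartheta_\gamma(c_\gamma)$.

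The group $1+sR$ acts on $r^-_\gamma$ by multiplication, preserving $\nu$, $J_\gamma$ and $\psi_0$. The average of $\vartheta_\gamma(c)$ under this action vanishes unless $c$ kills the class of the polar part, which means that $c\in J_\gamma$. If $c=\Delta_\gamma\Delta'-r^-_\gamma r^+$, then $\vartheta_\gamma(c)=\psi(r^+(0)/\Delta_\gamma(0))$ by \eqref{res}. So the average is
\begin{equation}\label{avg}
1_{J_\gamma}(c)\,\psi\big(r^+(0)/\Delta_\gamma(0)\big).
\end{equation}

We first check convergence. On $\wt\cZ_0$, the character $r\mapsto[e_{ii},sr]$ runs through the dual of $R/a_i$. By Lemma \ref{gauss}, the positive numbers $|R^3/\Lambda_e|^{-2}$ are the Fourier coefficients of a continuous function on $\prod R/a_i$. Hence
\[\sum_e|R^3/\Lambda_e|^{-2}=\int\prod_\gamma\vartheta_\gamma(sc_\gamma)\,d\nu^*(\mu).\]
By \eqref{avg}, the support of $\wt\Phi$ has $\wh\nu$-mass at most $\mathcal M$. So $\wt\Phi$ is integrable.

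For $\theta\in(1+sR)^3$, let $\cZ_\theta$ be the set $\cZ$ formed with $b_{\beta_i}\theta_i$ in place of $b_{\beta_i}$. Its part with $\val\Delta_\alpha(0)\le n$ has mass $\iint\prod d(\Delta_\alpha,c_\alpha)\,d\nu_{a\theta}\,d\Delta$. Scaling the $\mu_i$ shows that this expression is unchanged when $\theta_i$ is multiplied by a square in $\cO^\times$. The set $\cO^{\times2}(1+sR)$ is open in $R$, so the average of the mass over $\theta$ is $\ll\mathcal M$. Thus $\Phi$ is integrable on $\cZ_\theta$ for almost all $\theta$. Taking $n$ large and using \eqref{hb}, we also see that $h_b$ is finite.

Now insert Lemma \ref{gauss} into \eqref{tPhi}. The sum over the $e_{ii}$ becomes the absolutely convergent Fourier series, evaluated at $a$, of a continuous function on $\prod(a_i+sR)/a_isR$. This gives
\[\int_{\wt\cZ_0}\wt\Phi\,d\wh\nu=\int_{\wt Y^\circ(\dS)}\psi_0\ \EE_\theta\int\eta([t_0,\mu(0)])\prod_\gamma|R/J_\gamma|\,\vartheta_\gamma(c_\gamma)\,d\nu_{a\theta}(\mu)\,d\nu.\]
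We may replace $\vartheta_\gamma(c_\gamma)$ by its average \eqref{avg}. The solutions $(r^+_\gamma,\Delta'_\gamma)$ of $\det y_\gamma=c_\gamma$ have $\nu$-mass $|R/J_\gamma|\,1_{J_\gamma}(c_\gamma)$. Comparing with \eqref{Phi}, we obtain
\[\int_{\wt\cZ_0}\wt\Phi\,d\wh\nu=\EE_\theta\int_{\cZ_\theta}\Phi\,d\nu.\]
Proposition \ref{clean} and \eqref{hb} now give \eqref{goal} for $h_b$.
\end{proof}

\subsection{Convergence}\label{sec-conv}
\begin{proof}[Proof of Lemma \ref{finite}]
Constants may depend on $F$, $b$ and $n$. Each $\Delta_\alpha$ has at most $n$ prime factors. By Weierstrass preparation, we may replace $\Delta_\alpha$ by its distinguished polynomial, of degree $d_\alpha$, and $d\Delta_\alpha$ by the Haar measure on its coefficients. Put
\[Y=1+\sum_\alpha d_\alpha+\val\operatorname{disc}\Big(s\prod b_\alpha\prod\Delta_\alpha\Big),\]
the discriminant being that of the distinguished polynomial. For squarefree $a$, let $q^{\iota(a)}$ be the index of $A=R/a$ in its normalization $A'$. We have $\iota(a_i)\le Y$ and $\iota(\Delta_\alpha)\le Y$.

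Firstly, take $a=\Delta_\alpha$. Since $\vol(rA^\times)\le|A/r|^{-1}$, the number $d(a,c)$ is at most the number of principal ideals of $A$ containing $c$. Sorting these by their valuations gives
\[d(a,c)\le[A'^\times:A^\times]\prod_{w\mid a}(1+\val_wc)\le2q^{\iota(a)}\prod_{w\mid a}(1+\val_wc).\]
For $w\mid\Delta_\alpha$ we have $\val_w(sp_\alpha)\le Y$.

Secondly, take $a=a_i$ and put $n'=\val a(0)$. The corresponding factor of $\nu^*$ has mass $\int_{A^2}|A/(v_1,v_2)|\,dv$. An ideal $J\subset R$ of colength $N$ containing $a$ determines a partition $n'\ge k_0\ge k_1\ge\cdots$ of $N$, where $\varpi^{k_j}$ generates the coefficients of $s^j$ in $J\cap s^jR$. Given $J'=(J:s)$, we have $J=sJ'+(\varpi^{k_0}+sr)$ with $r\in R/J'$ and $sr\equiv-\varpi^{k_0}$. This leaves at most $q^{k_1}$ choices. By induction there are at most $(N+1)^{n'}q^N$ such ideals. Each contributes at most $q^{-N}$ to the integral.

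So the colengths $N\le N_0$ contribute $\ll(N_0+1)^{n'+1}$. Comparison with $A'$ gives $\int|A/(v_1,v_2)|^{3/2}dv\ll q^{5\iota(a)}$, so the others contribute $\ll q^{5\iota(a)-N_0/2}$. Taking $N_0=10\iota(a)$ shows that $\nu^*$ has mass $\ll Y^C$.

Thirdly, the image of $\nu^*$ modulo the $a_i$ is at most $q^{CY}$ times the product of the fibre measures on the integral cones $\det=0$ over the fields $k(w)$. For matrices of rank one, $(\mu,\mu')$ is a product of two determinants of pairs of vectors. Hence, for $w\mid\Delta_{\gamma_j}$,
\[\nu^*\{\val_w(\mu_j,\mu_{j+1})\ge N\}\ll q^{CY-N/2}.\]
These three bounds show that the inner integral in $\mathcal M$ is $\ll Y^{C}\prod_\alpha q^{\iota(\Delta_\alpha)}$, for a larger $C$.

Finally, write a distinguished polynomial of degree $d$ as the characteristic polynomial of an element $x$ of the radical $\fm_E\subset\cO_E$, where $E$ is an \'etale $F$-algebra with discriminant $\mathfrak d_E$. This change of variables turns $q^{\iota(\Delta)}d\Delta$ into $|\mathfrak d_E|\,|\mathrm{Aut}\,E|^{-1}dx$. By Serre's mass formula \cite{Se}, the fields of degree $d$ and given residue degree have total mass at most $q^{-d}$. So the algebras with at most $n$ factors have total mass at most $(d+1)^{2n}q^{-d}$.

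Put $d=1+\sum d_\alpha$. The discriminant in $Y$ is a constant times a product of $O(d^2)$ non-constant affine functions of the $x_\alpha$. The linear part of each takes a value of valuation $O(d^2)$, because $\val\mathfrak d_E\ll d^2$. So for fixed algebras, the mean of $Y^C$ is bounded by a polynomial in $d$. The sum over the degrees converges.
\end{proof}

\section{Global periods}\label{sec-global}

\subsection{Preliminary results}\label{sec-inputs}
We use three results from the literature. Let $I(s)$ be the degenerate principal series of $\PGSp_6(\A)$ attached to the Siegel parabolic, normalized as in \cite{HK}. Its Eisenstein series $E(g,\Psi_s)$ is holomorphic at $s=0$. For a cusp form $\varphi$ on $G(\A)$ put
\[\cW(\varphi)=\int_{[N^-]}\varphi(n)\ov{\psi_N(n)}\,dn,\qquad
Z(\varphi,\Psi_s)=\int_{[\PGSp_6]}\int_{[V]}\varphi(vg)\ov{\psi_V(v)}E(g,\Psi_s)\,dv\,dg.\]

\begin{thm}[\cite{GR} for $A_5$, \cite{G1} for $D_6$, \cite{G2} for $E_7$]\label{RS}
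The integral $Z$ vanishes on non-generic cuspidal representations. On a generic $\pi$ it is an Euler product of local integrals of Whittaker functions. For unramified data the local integral is
\[L(s+\tfrac12,\pi_v,\rho)\,\zeta_v(2s+2)^{-1}\zeta_v(4s+2)^{-1}.\]
For any place and any given $s$, there are data for which the local integral does not vanish at $s$.
\end{thm}
As in Remark \ref{basic}, a change in the conductor of $\psi_v$ only translates the data.

For $\phi\in\mathcal S(D_\A^3)$, let $\Psi_\phi\in I(0)$ extend $g\mapsto\omega(g)\phi(0)$. Let $d=(d_1,d_2)\in(D_\A^\times)^2$ and $c=\Nm d_2/\Nm d_1$. Put $g_c=\diag(1,c,1,c,1,c)$. The theta kernel for similitudes is
\[\theta(g_cg,d;\phi)=|c|^3\sum_{\mu\in D^3}\omega(g)\phi(d_1^{-1}\mu d_2),\qquad g\in\Sp_6(\A).\]

\begin{thm}[Siegel--Weil formula, {\cite[\S4]{HK}}]\label{SW}
The representation $I(0)$ is a direct sum indexed by collections of local quaternion algebras. The Eisenstein series vanishes on the summands which do not come from a global $D$. The summand of $D$ is generated by the $\Psi_\phi$, and $E(g,\Psi_\phi)$ is a fixed positive multiple of the integral of $\theta$ over $[\mathrm O(D)]$.
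\end{thm}
Sign characters do not occur in $\mathcal S(D_v^3)$, so one may integrate over $[\mathrm{SO}(D)]$ instead. If $D$ is split, the integral is regularized \cite{HK,Ic1}. One first applies to $\phi$ a Hecke operator of the orthogonal group at an auxiliary finite place. It acts by $1$ on the trivial representation and makes $\theta$ rapidly decreasing in $d$.

\begin{thm}[{\cite[Theorem A]{AG}}]\label{AG}
Let $H$ be a spherical subgroup of a split real reductive group. Consider a distribution which is left equivariant under a generic character of $N^-$, right equivariant under a character of $H$, and an eigenvector of the centre $\mathfrak z$ of the enveloping algebra. If it vanishes on the open $B^-\times H$-orbits, then it is zero.
\end{thm}

\subsection{Rapid decay}
Let $(H,N_0,E)$ be either $(\PGSp_6,V,E(\cdot,\Psi))$, with $\Psi\in I(0)$ spherical at a finite place $v$, or $(\PGL_2,U^\pm,1)$. Let $\cF$ be the Fourier coefficient along $N_0$ for its generic character. Let $\cH_v(G)$ and $\cH_v(H)$ be the spherical Hecke algebras. The function $E$ is an eigenfunction of $\cH_v(H)$.

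\begin{lem}\label{decay}
There is an element $\mathsf z\in\cH_v(G)\otimes\cH_v(H)$ with the following properties.
\begin{enumerate}
\item Let $f$ be a Schwartz function on $G(\A)$ whose $v$-component is the unit. Then $\mathsf z\cdot\cF(R(f)\varphi)$ is rapidly decreasing on $[H]$, uniformly for $\varphi$ spherical at $v$ in the unit ball of $L^2([G])$. Here $\cH_v(G)$ acts on $\varphi$, and $\cH_v(H)$ acts on the Fourier coefficient.
\item The element $z\in\cH_v(G)$ obtained by evaluating $\mathsf z$ at the eigenvalue of $E$ is non-zero on every tempered unramified representation.
\end{enumerate}
\end{lem}
\begin{proof}
By reduction theory, $[H]$ is covered by the points $cak$. Here $c$ lies in a compact subset of a Borel subgroup $B_H(\A)$, $k$ lies in a compact set, and $a=\lambda(\varpi_v^{-1})$ for a dominant cocharacter $\lambda$ of $H$. Cut the dominant chamber by the root hyperplanes of $G$. Write $\lambda$ in terms of the rays of its cone and take the ray with the largest coefficient. This gives finitely many regions, each with a dominant cocharacter $\nu\ne0$, on which $|\alpha(a)|\gg\|a\|^\epsilon$ for all roots $\alpha$ of $G$ with $\langle\alpha,\nu\rangle>0$. We construct $\mathsf z$ for one region and then take the product. We may absorb $k$ into $f$, since by the Banach--Steinhaus theorem our bounds are uniform for $f$ in compact sets.

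Let $\fg=\bigoplus\fg_{j,i}$, where $j$ is half the Dynkin grading and $i$ is the $\nu$-weight. Then $\Lie N_0$ is the sum over $j\ge1$. Its character is given by some $\sff\in\fg_{-1,0}$, and $\operatorname{ad}\sff$ is injective for $j\ge1$. Following \cite{GGS}, let $N_t$ have Lie algebra $\bigoplus_{j+ti>1/2}\fg_{j,i}$, for generic $t\ge0$. The element $\sff$ defines a character of $N_t$, and $B_H$ normalizes the group and the character. Let $\cF_t$ be the corresponding Fourier coefficient.

At a critical value of $t$, the space $j+ti=\frac12$ splits as $\fw_-\oplus\fw_+$ according to the sign of $i$. The first summand leaves $N_t$ and the second enters. The pairing $\langle\sff,[\cdot,\cdot]\rangle$ between them has no kernel in $\fw_-$. Let $\fw_0$ be its kernel in $\fw_+$. We cross the critical value in two steps.
\begin{itemize}
\item The element $(ca)^{-1}$ contracts $\fw_0$. By the usual approximation by the constant term, integrating further over $[\fw_0]$ changes $\cF_t(R(f)\varphi)(ca)$ by a rapidly decreasing function.
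\item By root exchange \cite[Lemma 7.1]{GRS}, the result is the integral of the next Fourier coefficient over $\fw_-(\A)$. We move the variable of integration to the right of $ca$, which produces a modulus character. By Dixmier--Malliavin, $f$ is a sum of left convolutions with test functions on the next group $N_t(\A)$. These insert a Schwartz function on $\fw_-(\A)$, so the integral can be absorbed into $f$.
\end{itemize}
After finitely many steps we obtain a Schwartz function $f^\sharp$, independent of $\varphi$, such that
\[\cF(R(f)\varphi)(ca)=\delta_-(ca)\,\cF_\infty(R(f^\sharp)\varphi)(ca)+\text{a rapidly decreasing function}.\]
Here $\delta_-$ is the modulus character of the quotient of $\Lie N_0$ with weights $i<0$.

The coefficient $\cF_\infty$ factors through the constant term along the parabolic subgroup of $G$ defined by $\nu$. It commutes with the left translation $\tau$ by $\nu(\varpi_v^{-1})$. By the Satake isomorphism, $\delta_-\cF_\infty$ is killed by
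\[A(\tau)=\prod_{\nu'\in W_G\nu}(\tau-q_v^{c_1}e^{\nu'})\in\cH_v(G)[\tau],\qquad c_1=\frac12\sum_{i>0}i\dim\fg_{0,i}.\]
To compute $c_1$ we used that each $\fg_j$ is a self-dual $H$-module. In our region, $\cF(R(f)\varphi)$ is also approximated by its constant term along the parabolic subgroup of $H$ defined by $\nu$. This constant term is killed by
\[B(\tau)=\prod_{\nu''\in W_H\nu}(\tau-q_v^{c_2}e^{\nu''})\in\cH_v(H)[\tau],\qquad c_2=\frac12\sum_{i>0}i\dim\mathfrak h_i.\]
Let $\mathsf z$ be the resultant of $A$ and $B$. It lies in the ideal they generate, which gives (1).

For $\PGSp_6$ write $\nu=(\nu_1\ge\nu_2\ge\nu_3\ge0)$. Up to trivial summands $\fg_0/\mathfrak h$ is $\wedge^2W$, so $c_1-c_2=2\nu_1+\nu_2$. The Satake parameter of $E$ has exponents $(1,0,-1)$, so $|e^{\nu''}|\le q_v^{\nu_1+\nu_2}$ on it. For $\PGL_2$ and $\nu=(\nu_1,-\nu_1)$, the corresponding exponents are $2\nu_1$ and $\nu_1$. In both cases $\nu_1>0$, while $|e^{\nu'}|=1$ on tempered parameters. So $A$ and $B$ have no common root there, which gives (2).
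\end{proof}

\subsection{The identity of periods}\label{sec-id}
\begin{proof}[Proof of Theorem \ref{identity}]
After rescaling $\psi$, we may assume that it is unramified at $v_0$. Let $\cH$ be the spherical Hecke algebra outside $S$. For $h\in\cH$, let $f'_h$ and $(f_h,\phi)$ have the given components at $S$ and be attached to $h$ outside $S$. They match at every place by Theorem \ref{FL}. If $D$ is split, we apply the regularizing operator to $\phi$ at a place different from $v_0$, and the same combination of $H_D\times H_D$-translations to $f'_h$. This preserves matching and changes neither side of the theorem.

Let $K_f(x,y)=\sum_\gamma f(x^{-1}\gamma y)$ be the automorphic kernel, and put
\begin{align*}
J_h(d_1,d_2)&=\int_{[U^-]\times[U]}K_{f'_h}(u'd_1,ud_2)\ov{\psi_U(u')}\psi_U(u)\,du'\,du,\\
I_h(g)&=\int_{[N^-]\times[V]}K_{f_h}(n,vg)\ov{\psi_N(n)}\psi_V(v)\,dn\,dv.
\end{align*}
The function $I_h$ has compact support on $[\PGSp_6]$. Only the open cells contribute to the kernels. Unfolding gives, up to constants depending on the measures,
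\[J_h(d)=\sum_{m\in M_D(k)}O(f'_h;d_1^{-1}md_2),\qquad
\int_{[\Sp_6]}I_h(gg_c)\,\theta(gg_c,d;\phi)\,dg=\sum_{m\in M_D(k)}\wt O(f_h,\phi;d_1^{-1}md_2).\]
In the second formula, the integration over the root groups of the $-\beta_i$ in $[N^-]$ selects the terms of $\theta$ with $\Nm\mu_i=\beta_i(t)^{-1}$. We also used $d_1^{-1}[t,\mu]d_2=[tg_c,d_1^{-1}\mu d_2]$. The two sums are equal. Integrate over $d$ and apply Theorem \ref{SW}. This gives an identity of absolutely convergent integrals
\begin{equation}\label{RTF}
\int_{[H_D]^2}J_h(d)\,dd=c\int_{[\PGSp_6]}I_h(g)E(g,\Psi_\phi)\,dg.
\end{equation}

By Dixmier--Malliavin, $f_h$ is a finite sum of terms $f_1*h*f_2^*$. Here the $f_i$ are independent of $h$, right spherical outside $S$, and have unit component at $v_0$. Then
\[K_{f_h}(x,y)=\sum\langle R(h)k_2(y),k_1(x)\rangle,\]
where $k_i(x)\in L^2([G])$ represents the linear form $\varphi\mapsto R(f_i)\varphi(x)$. The same holds for $f'_h$.

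The non-compact integrations in \eqref{RTF} are over $[\PGSp_6]$ and, if $D$ is split, over two copies of $[\PGL_2]$. Take the element $z$ of Lemma \ref{decay} at $v_0$ for each of them, passing to the adjoint when the integration is in the second variable of the kernel. Let $z_0$ be their product. Replace $h$ by $hz_0$ in \eqref{RTF}. By absolute convergence, the eigenvalues of $E$ may be turned into Hecke operators of $H$ acting on the kernel, so that each $z$ becomes $\mathsf z$. By Lemma \ref{decay}(1), all the integrations can then be carried out on the vectors $k_i$ inside $L^2$.

Thus \eqref{RTF} says that a finite sum of matrix coefficients $\langle R(h)\xi,\xi'\rangle$ vanishes for all $h\in\cH$. The vectors lie in the part of $L^2([G_D])\oplus L^2([G])$ which is spherical outside $S$. By the bicommutant theorem, the same sum vanishes with $R(h)$ replaced by the orthogonal projection onto the $\cH$-eigenspace of $\pi$.

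This eigenspace lies in the discrete spectrum, because Satake parameters vary along every continuous family. It is cuspidal by \cite[Proposition 4.10]{Cl}, because $\pi_{v_0}$ is tempered. On cusp forms all the periods converge, so we can undo the passage from $z$ to $\mathsf z$. We obtain the identity of the theorem multiplied by $z_0(\pi_{v_0})$. This number is non-zero by Lemma \ref{decay}(2).
\end{proof}

\subsection{Non-vanishing}\label{sec-nv}
\begin{proof}[Proof of Theorem \ref{main}]
Take for $S$ the set of infinite places, and use basic data at all finite places. We identify $\Pi$ with the $G(k_\infty)$-module of its vectors which are spherical at all finite places. The translations of Remark \ref{basic} are understood in $\cW$ and $Z$. For $f\in C_c^\infty(G(k_\infty))$ and $\Psi\in I_\infty(0)$ put
\[I(f,\Psi)=\sum_{\varphi\in\Pi}\cW(R(f)\varphi)\ov{Z(\varphi,\ov\Psi)}.\]

Firstly, we show that $I\ne0$. Let $\Pi_0$ be the largest closed submodule on which $\cW$ vanishes, and let $\Pi_1$ be its orthogonal complement. By the Casselman--Shalika formula, $\Pi_0$ generates non-generic representations, so $Z$ vanishes on it. By Theorem \ref{RS} and our hypothesis on the central value, $Z$ does not vanish on $\Pi$. Hence it does not vanish on $\Pi_1$. Let $\varphi_f\in\Pi$ represent the linear form $\cW\circ R(f)$, so that $I(f,\Psi)=\ov{Z(\varphi_f,\ov\Psi)}$. The vectors $\varphi_f$ form a dense subspace of $\Pi_1$ which is stable under convolution. The form $Z$ becomes $L^2$-continuous after any convolution, so it cannot vanish on all the $\varphi_f$.

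Secondly, we show that $I$ is $\mathfrak z$-finite. Let $\pi'$ be generated by an irreducible summand of $\Pi_1$. It is generic and has the same finite $L$-factors as $\pi$. Our $L$-function is a Langlands--Shahidi $L$-function, for the Heisenberg parabolic of $E_6$, $E_7$ or $E_8$. So its functional equation \cite{Sh} shows that $\pi'$ and $\pi$ have the same archimedean $\gamma$-factor.

Write $L_\infty(s,\pi',\rho)=\prod_j\Gamma_{\mathbb R}(s+m_j)$. By unitarity, $\operatorname{Re}m_j\ge-C$ with $C$ independent of $\pi'$. The zeros of the $\gamma$-factor far to the left therefore determine the $m_j$ modulo $2\mathbb Z$, and bound them. So there are only finitely many possible multisets $\{m_j\}$. Since the real parts of the exponents of $\pi'_\infty$ are bounded, this leaves finitely many infinitesimal characters.

By Frobenius descent, $I$ is a non-zero $\mathfrak z$-finite distribution on $G(k_\infty)$. It is equivariant on the left under a generic character of $N^-$, and on the right under a character of the product of $V$ with the Siegel parabolic of $\PGSp_6$. This product is spherical in $G$, because the Borel subgroup of $\SL_2^3$ has an open orbit on the Lagrangian Grassmannian. If $I$ vanished on the open cell, so would some non-zero $\mathfrak z$-eigenvector in $\mathfrak z\cdot I$, contrary to Theorem \ref{AG}.

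Hence $I(f,\Psi)\ne0$ for some $f$ supported in the open cell and some $\Psi$, which we may take to be finite under a maximal compact subgroup. By Theorem \ref{SW}, after translating $f$ and $\Psi$ by an element of $\PGSp_6(k_\infty)$, we may assume that $\Psi=\Psi_\phi$ for a global quaternion algebra $D$. This algebra is split at all finite places. By \S\ref{sec-orb}, the pair $(f,\phi)$ matches some $f'$ supported in the open cell of $G_D(k_\infty)$. Theorem \ref{identity} shows that $\cP$ is non-zero on $\Pi_D$, and hence on one of its irreducible summands.
\end{proof}

\end{document}
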